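\documentclass[centertags]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

\title{Singularity of harmonic measure under an exponential moment}
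\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random walk on a cocompact Fuchsian group has singular
hitting measure as soon as it has an exponential moment of a certain
order. This order depends only on the covolume and is bounded by an
absolute constant. Singularity was known for finitely supported walks,
and it fails for exponential moments of small order. The proof compares
the walk with Brownian motion on a Schottky cover and finds an
obstruction in the Riemann--Roch theorem.
\end{abstract}
\maketitle

\section{Introduction.}

Furstenberg \cite{Fur} showed that every lattice in
$\op{PSL}_2(\R)$ carries a random walk whose hitting measure on the
circle is Lebesgue measure. The Lyons--Sullivan discretization of
Brownian motion gives another such walk. For a cocompact lattice, its
step distribution has full support and a finite exponential moment
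\cite{LS,BL,BP}. Connell and Muchnik \cite{CM1,CM2} realized far more
general measures as hitting measures, including the Gibbs measures of
negatively curved groups, with any positive H\"older density. All of
these constructions use infinitely supported walks, and they leave open
how thin the tails can be made.

The singularity conjecture \cite{KLP,DKN} concerns the extreme case. It
predicts that a finitely supported walk on a discrete group never has
an absolutely continuous hitting measure. For cocompact Fuchsian groups
it was recently proved by B\'enard \cite{Ben} and, independently, by
Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bog} then treated
cocompact Kleinian groups and some lattices in higher dimension. Finite
support is essential to both Fuchsian proofs. In \cite{Ben} it makes a
winding covariance a rational function of a character. In \cite{KT} it
forces paths to cross a strip with finitely many orbits of points. For
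infinite support, some necessary conditions for absolute continuity are
known (see \cite{Ben,Kos}). To our knowledge, however, no decay
condition on the tails, however strong, was known to imply singularity.

We show here that a single exponential moment suffices. Let $\D$ be the
hyperbolic plane of curvature $-1$, with base point $o$, and let
$\Ga<\op{PSL}_2(\R)$ be a cocompact lattice, possibly with torsion. Let
$\mu$ be a probability measure whose support generates $\Ga$ as a
group, and let $Z_n$ be the product of $n$ independent elements of law
$\mu$. The \emph{hitting measure} $\nu$ is the law of
$\lim Z_no\in\pa\D$. Write $k(\Ga)$ for the least positive integer $k$
with
\begin{equation}\label{eq:k}
k^2\op{Area}(\Ga\backslash\D)>4\pi(2k+1).
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Ga$ and $\mu$ be as above. If
\[
\sum_{\ga\in\Ga}\mu(\ga)\,e^{\alpha\, d(o,\ga o)}<\infty
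\qquad\text{for some }\alpha>2k(\Ga),
\]
then $\nu$ is singular with respect to Lebesgue measure.
\end{theorem}

Thus any $\alpha>6$ works for all closed surfaces, and any $\alpha>2$
works in genus at least $5$. Since the area is at least $\pi/21$, any
$\alpha>338$ works for all cocompact Fuchsian groups. In particular,
every walk with superexponential moment has singular hitting measure.
By the Lyons--Sullivan examples, the theorem is optimal up to the value
of the constant. The supremum $\alpha(\Ga)$ of the orders of
exponential moment compatible with absolute continuity satisfies
\[
0<\alpha(\Ga)\le 2k(\Ga)\le 338.
\]
For Fuchsian groups that are not cocompact, singularity was already
known under weaker moment conditions \cite{GLJ,GMT,KZ}.

\begin{corollary}\label{cor:dim}
Under the hypotheses of Theorem \ref{thm:main}, $\nu$ is carried by a
set of Hausdorff dimension less than $1$.
\end{corollary}

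When the support generates $\Ga$ as a semigroup, the dimension of $\nu$
is the ratio of the entropy $h$ to the drift $\ell$ \cite{Tan}. The
corollary then gives the strict inequality $h<\ell$.

We deduce Theorem \ref{thm:main} from a more general statement about
Schottky groups. Let $F$ be a Schottky group with domain of
discontinuity $\Om$ and limit set $\La$, and let $d$ be the hyperbolic
distance in $\Om$. Fix $z_0\in\Om$. A representation $\rho$ of $F$ on a
finite dimensional complex vector space $V$ has \emph{growth less than
$\alpha$} if
\begin{equation}\label{eq:growth}
\norm{\rho(\ga)}\le Ce^{\kappa\, d(z_0,\ga z_0)}\qquad(\ga\in F)
\end{equation}
for some $C$ and some $0\le\kappa<\alpha$. Let $\mathcal H(\rho)$ be
the space of harmonic functions $u:\Om\to V$ satisfying
$u(\ga z)=\rho(\ga)u(z)$. Periodic chains are described in Definition
\ref{def:chain}.

\begin{theorem}\label{thm:comparison}
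Suppose that $\La$ is not contained in a circle. Consider an
$F$-periodic chain on $X\subset\Om$ with an exponential moment of order
$\alpha$. If one of its hitting measures on $\La$ is not singular with
respect to the harmonic measure of $\Om$, then
\[
\dim\mathcal H(\rho)\le \abs{X/F}\cdot\dim V
\]
for every representation $\rho$ of growth less than $\alpha$.
\end{theorem}

For $V=\op{Sym}^{2k}\C^2$ the right side is linear in $k$, while the
Riemann--Roch theorem makes the left side at least quadratic. This is
the source of \eqref{eq:k}.

To prove Theorem \ref{thm:comparison}, we first show that the chain and
Brownian motion have proportional fluxes through the curves of the
Schottky configuration. We then attach a transfer operator to each
process, with the equivariant harmonic functions as fixed points. The
fluxes and a unique continuation property show that the Brownian
operator is, up to completion, a quotient of a restriction of the
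discrete one. The exponential moment is used to make the discrete
operator quasi-compact. We need neither Ancona's inequalities nor any
regularity of the density.

Several ingredients have precedents. Comparing the two processes
through their flux across a cut is related to the comparison of
currents in \cite{KT}. Twisted coefficients and holomorphic bundles
enter the problem in \cite{Ben}, there for characters. The passage from
equal fluxes to a subquotient is modelled on minimal realizations in
linear systems theory \cite{Kal}, and on the comparison of transfer
operators on different Banach spaces in \cite{BT}. Appendix
\ref{app:uc} adapts a classical removability argument
(cf.\ \cite{AB}).

Finally, we do not determine $\alpha(\Ga)$. The Riemann--Roch count
also has no evident substitute for hyperbolic $3$-manifolds, and we
make no claim about them.

\section{Schottky groups and periodic chains}\label{sec:prelim}

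\subsection{The tree}
Let $F$ be a Schottky group of rank $g\ge2$. Thus there are $2g$ smooth
Jordan curves in $\hat\C$ bounding disjoint closed discs, and each of
the free generators $s_1,\dots,s_g$ maps the exterior of one curve onto
the interior of its partner. Put $S=\{s_1^{\pm1},\dots,s_g^{\pm1}\}$.
The quotient $M=F\backslash\Om$ is a closed Riemann surface of genus
$g$. The symbols $d$, $dA$, $\nabla$ and $\Delta$ refer to the
hyperbolic metric of $\Om$.

The translates of the curves cut $\Om$ into tiles, and the dual graph
is the Cayley tree of $F$. Edges are always oriented, and $-e$ is the
reverse of $e$. An edge $e$ crosses a curve $c_e$. Let $D_e$ be the
component of $\hat\C\setminus c_e$ into which $e$ points. Let $\one_e$
be its indicator function, and put $\La_e=\La\cap D_e$.

We write $e\to f$ if $f$ begins where $e$ ends and $f\ne-e$. We write
$e\to^nf$ if $f$ is reached from $e$ in $n$ such steps, and $e<f$ if
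this holds for some $n\ge1$. Distinct curves are at distance at least
some $\delta>0$. Hence $d(c_e,c_f)\ge n\delta$ when $e\to^nf$.

For $s\in S$, let $e_s$ be the edge from the base tile to its translate
by $s$, so that $s^{-1}e_s=-e_{s^{-1}}$. The discs $D_e$ shrink to a
point along each ray of the tree. This identifies $\La$ with the space
of infinite reduced words, and $\La_{e_s}$ with the words beginning
with $s$. The \emph{shift} $\tau:\La\to\La$ equals $s^{-1}$ on
$\La_{e_s}$.

Choose, equivariantly, smooth annular collars $A_e=A_{-e}$ of the
curves, with disjoint compact closures in $\Om$. Choose also,
equivariantly, smooth functions $\chi_e:\Om\to[0,1]$ such that
$\chi_{-e}=1-\chi_e$ and $\chi_e=\one_e$ outside a compact subset of
$A_e$.

\subsection{Brownian motion}
Since $F$ is not amenable, the spectrum of $-\Delta$ on $L^2(\Om)$ is
bounded away from zero \cite{Bro}. So $G_\Om=(-\Delta)^{-1}$ is
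bounded. By completeness of the metric, $\Delta$ is essentially
self-adjoint, and therefore
\begin{equation}\label{eq:green}
w=-G_\Om\Delta w\qquad\text{for smooth $w$ with }w,\Delta w\in L^2(\Om).
\end{equation}
In particular, there is no nonzero harmonic function in $L^2(\Om)$.

Brownian motion with generator $\Delta$ is transient, so it converges
to a point of $\La$. The law $\omega_z$ of the limit, starting from
$z$, is the harmonic measure of $\Om$. For bounded Borel $\varphi$ on
$\La$ put $h^\Om_\varphi(z)=\int\varphi\,d\omega_z$. We write $h^\Om_e$
when $\varphi$ is the indicator of $\La_e$. Then
\begin{equation}\label{eq:hOm}
h^\Om_e=\lim_{t\to\infty}\exp(t\Delta)\chi_e=\chi_e+G_\Om\Delta\chi_e.
\end{equation}

\subsection{Periodic chains}

\begin{definition}\label{def:chain}
Let $X\subset\Om$ be a nonempty $F$-invariant set with $X/F$ finite. We
take it to be disjoint from the curves $c_e$, as can be arranged by
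perturbing them. An \emph{$F$-periodic chain} on $X$ is a Markov kernel
$P$ such that
\begin{enumerate}
\item $P(\ga x,\ga y)=P(x,y)$ for $\ga\in F$, and $\sum_xP(x,y)=1$ for
all $y$;
\item the graph joining $x$ to $y$ whenever $P(x,y)>0$ is connected;
\item $P$ has norm less than $1$ on $\ell^2(X)$.
\end{enumerate}
It has an \emph{exponential moment of order $\alpha$} if
$\sum_yP(x,y)e^{\alpha d(x,y)}<\infty$ for all $x$.
\end{definition}

Fix such a chain, with $\alpha>0$, and put
$G_X=(1-P)^{-1}=\sum_{n\ge0}P^n$.

\begin{lemma}\label{lem:cross}
For every edge $e$ and every $0\le\beta<\alpha$,
\[
\sum_{x,y}P(x,y)\abs{\one_e(y)-\one_e(x)}e^{\beta d(x,y)}<\infty.
\]
\end{lemma}

\begin{proof}
Translate $x$ into a finite set $X_0$ of orbit representatives. The sum
becomes
\[
\sum_{x\in X_0}\sum_yP(x,y)e^{\beta d(x,y)}\,
\#\{\ga\in F: c_{\ga e}\text{ separates $x$ from $y$}\}.
\]
The last factor is at most $1+d(x,y)/\delta$.
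\end{proof}

\begin{lemma}\label{lem:converge}
From every $x\in X$ the chain converges almost surely to a point of
$\La$. If $\nu_x$ is the law of the limit and
$h^X_e(x)=\nu_x(\La_e)$, then $h^X_e-\one_e\in\ell^2(X)$.
\end{lemma}

\begin{proof}
The expected number of steps that cross $c_e$ is obtained by applying
$G_X$ to the function
$x\mapsto\sum_yP(x,y)\abs{\one_e(y)-\one_e(x)}$. This function lies in
$\ell^1\subset\ell^2$, so the expected number is finite. The chain is
also transient. Hence the path eventually stays on one side of each
curve and visits each tile finitely often, so it converges to a point
of $\La$. Finally,
$h^X_e=\lim P^n\one_e=\one_e+G_X(P\one_e-\one_e)$, and
$P\one_e-\one_e\in\ell^1$.
\end{proof}

The $\nu_x$ are the \emph{hitting measures} of the chain. We put
$h^X_\varphi(x)=\int\varphi\,d\nu_x$, so that
$Ph^X_\varphi=h^X_\varphi$.

\begin{lemma}\label{lem:ergodic}
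Let $\varphi$ be a bounded $F$-invariant Borel function on $\La$. There
is a constant to which $\varphi$ is equal $\nu_x$-almost everywhere for
every $x$. The same holds for the measures $\omega_z$.
\end{lemma}

\begin{proof}
The function $h^X_\varphi$ descends to a harmonic function for the
chain on $X/F$. This finite chain is doubly stochastic and connected,
hence irreducible. So $h^X_\varphi$ is constant. By martingale
convergence, $h^X_\varphi$ tends along almost every path to the value
of $\varphi$ at the limit point. For Brownian motion, use instead that
harmonic functions on $M$ are constant.
\end{proof}

\section{Fluxes}\label{sec:flux}

For an edge $f$ put
\[
q_f(y)=(P^*\one_f-\one_f)(y)=\sum_xP(x,y)\big(\one_f(x)-\one_f(y)\big).
\]
If $c_f$ separates $x$ from $y$, then $d(y,c_f)\le d(x,y)$. Lemma
\ref{lem:cross} therefore gives
\begin{equation}\label{eq:q}
\sum_y\abs{q_f(y)}e^{\beta d(y,c_f)}<\infty\qquad(0\le\beta<\alpha).
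\end{equation}

\begin{definition}
The \emph{flux through $f$} of a function $u$ on $X$, respectively on a
neighborhood of $\overline{A_f}$, is
\[
\la^X_f(u)=\sum_yq_f(y)u(y),\qquad
\la^\Om_f(u)=\int u\,\Delta\chi_f\,dA.
\]
\end{definition}

The fluxes of the functions $h_\varphi$ are given by finite signed
measures on $\La$. Namely, $\la_f(h_\varphi)=\int\varphi\,d\sigma_f$,
where
\[
\sigma^X_f=\sum_yq_f(y)\,\nu_y,\qquad
\sigma^\Om_f=\int\Delta\chi_f(z)\,\omega_z\,dA(z).
\]
We omit the superscript in statements that apply to both processes. We
have
\begin{equation}\label{eq:kirchhoff}
\ga_*\sigma_f=\sigma_{\ga f},\qquad \sigma_{-f}=-\sigma_f,\qquad
\sum_{s\in S}\sigma_{e_s}=0.
\end{equation}
The first two identities are immediate. For the third, the function
$b=1-\sum_s\one_{e_s}$ has finite support in $X$, so
\[
-\sum_s\sigma^X_{e_s}=\sum_y(P^*b-b)(y)\,\nu_y
=\sum_xb(x)\Big(\sum_yP(x,y)\nu_y-\nu_x\Big)=0.
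\]
In the Brownian case, $1-\sum_s\chi_{e_s}$ has compact support and
$z\mapsto\omega_z(B)$ is harmonic, so Green's formula applies.

Define a finite signed measure on $\La$ by
\[
m=\sum_{s\in S}\sigma_{-e_s}\big|_{\La_{e_s}}.
\]

\begin{lemma}\label{lem:invariant}
The measures $m^X$ and $m^\Om$ are invariant under the shift.
\end{lemma}

\begin{proof}
Since $s^{-1}e_s=-e_{s^{-1}}$, equivariance gives
$\tau_*m=\sum_s\sigma_{e_s}|_{\La\setminus\La_{e_s}}$. By
\eqref{eq:kirchhoff}, the restriction of this measure to $\La_{e_t}$ is
that of $\sum_{s\ne t}\sigma_{e_s}=\sigma_{-e_t}$.
\end{proof}

\begin{lemma}\label{lem:positive}
We have $m^X(\La)>0$.
\end{lemma}

\begin{proof}
Fix an edge $e$. Put $b=\one_e$, $h=h^X_e$ and $v=h-b\in\ell^2$. Write
$Du=u(y)-u(x)$, and let $\sum'$ denote summation over $(x,y)$ with
weight $P(x,y)$. By definition,
\[
\sigma^X_{-e}(\La_e)+\sigma^X_e(\La_{-e})
={\sum}'Db\,(2h(y)-1)={\sum}'(Db)^2+2{\sum}'Db\;v(y).
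\]
Since $P$ is doubly stochastic and $(1-P)v=(P-1)b$, we have
\[
{\sum}'(Dv)^2=2\langle v,(1-P)v\rangle=2{\sum}'Db\;v(x).
\]
It follows that
\[
\sigma^X_{-e}(\La_e)+\sigma^X_e(\La_{-e})
={\sum}'\big((Db)^2+2\,Db\,Dv+(Dv)^2\big)={\sum}'(Dh)^2.
\]
The function $h$ is not constant, because $h-\one_e\in\ell^2$. By
connectedness the last sum is positive. Adding over
$e=e_{s_1},\dots,e_{s_g}$ gives $m^X(\La)$.
\end{proof}

\begin{proposition}\label{prop:flux}
Suppose that some $\nu_x$ and some $\omega_z$ are not mutually
singular. Then there is a constant $c$ such that
\[
\la^\Om_f(h^\Om_\varphi)=c\,\la^X_f(h^X_\varphi)
\]
for every edge $f$ and every bounded Borel function $\varphi$ vanishing
on $\La_f$.
\end{proposition}

\begin{proof}
Let $\psi$ be a real continuous function on $\La$, and put
$\psi^*=\limsup\frac1n\sum_{j<n}\psi\circ\tau^j$. Two words in the same
$F$-orbit have a common tail, so $\psi^*$ is $F$-invariant. By Lemma
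\ref{lem:ergodic} it is almost everywhere constant for the $\nu_x$, and
also for the $\omega_z$. By hypothesis the two constants agree. Call
their value $a(\psi)$. Then $\psi^*=a(\psi)$ almost everywhere for both
$\abs{m^X}$ and $\abs{m^\Om}$.

The positive and negative parts of $m$ are shift invariant. Indeed,
$m=\tau_*m^+-\tau_*m^-$ implies $\tau_*m^\pm\ge m^\pm$, and the total
masses agree. Birkhoff's theorem now gives
$\int\psi\,dm=a(\psi)\,m(\La)$ for both processes. Hence $m^\Om=c\,m^X$
with $c=m^\Om(\La)/m^X(\La)$, which is defined by Lemma
\ref{lem:positive}.

Every edge is a translate of some $-e_s$. By equivariance,
$\sigma^\Om_f=c\,\sigma^X_f$ on $\La\setminus\La_f$ for every $f$.
\end{proof}

\section{Transfer operators}\label{sec:transfer}

Fix a representation $\rho$ on $V$ satisfying \eqref{eq:growth}, a norm
on $V$, and a number $\beta$ with $\kappa<\beta<\alpha$.

Suppose that each edge $e$ is given a space $E_e$ of functions, that
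$\ga\in F$ carries $E_e$ onto $E_{\ga e}$, and that $E_f$ maps to $E_e$
by inclusion or restriction whenever $e\to f$. Let $E(\rho)$ be the
space of families $u=(u_e)$ with $u_e\in E_e\otimes V$ and
$u_{\ga e}\circ\ga=\rho(\ga)u_e$. The \emph{transfer operator} on
$E(\rho)$ is
\[
(Lu)_e=\sum_{e\to f}u_f.
\]
A family is determined by its $2g$ components $u_{e_s}$, and these are
arbitrary. When the $E_e$ are Banach spaces, we give $E(\rho)$ the norm
$\norm u=\max_s\norm{u_{e_s}}_{e_s}$.

We use three systems of spaces. The first is the space $E^0_e$ of
locally constant functions on $\La$ that vanish outside $\La_e$. It is
spanned by the indicators of the sets $\La_f$ with $f>e$. The other two
are defined below. We will need the following standard fact
(cf.\ \cite{Hen}).

\begin{lemma}\label{lem:index}
Let $L$ be a bounded operator on a Banach space. Suppose that
$\norm{L^nu}\le\frac12\norm u+\norm{Ku}$ for all $u$, where $n\ge1$ and
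$K$ is a compact operator into some Banach space. Then $1-L$ is
Fredholm of index zero.
\end{lemma}

\begin{proof}
For $0\le t\le1$ we have
\[
\tfrac12\norm u\le\norm{(1-t^nL^n)u}+\norm{Ku}
\le C\norm{(1-tL)u}+\norm{Ku}.
\]
So $1-tL$ has closed range and finite dimensional kernel. The index is
constant along a continuous path of semi-Fredholm operators
\cite[IV.5]{Kato}, and it vanishes at $t=0$.
\end{proof}

\subsection{The operator of the chain}
For a function $u$ on $X$ put
\[
\norm u_e=\sup_{x\in X\cap D_e}\abs{u(x)}e^{-\beta d(x,c_e)}
+\norm{(1-\one_e)u}_{\ell^2}.
\]
Then $\abs{u(x)}\le\norm u_e\,e^{\beta d(x,c_e)}$ for all $x$, so $Pu$
converges absolutely when $\norm u_e$ is finite. Let $E^X_e$ be the
Banach space of functions with $Pu=u$ and $\norm u_e<\infty$.

If $e<f$ and $x\in D_f$, then
\begin{equation}\label{eq:additive}
d(x,c_e)\ge d(x,c_f)+d(c_e,c_f).
\end{equation}
Hence $E^X_f$ is continuously included in $E^X_e$. By Lemma
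\ref{lem:converge}, $\varphi\mapsto h^X_\varphi$ maps $E^0_e$ into
$E^X_e$. By \eqref{eq:q}, every flux $\la^X_f$ is a bounded functional
on every $E^X_e$. Let $L_X$ be the transfer operator on $E^X(\rho)$.

\begin{proposition}\label{prop:discrete}
The operator $L_X$ satisfies the hypothesis of Lemma \ref{lem:index},
and
\[
\dim\ker(1-L_X)\le\abs{X/F}\cdot\dim V.
\]
\end{proposition}

\begin{proof}
We first show that $w\mapsto(1-\one_f)w$ is compact from $E^X_f$ to
$\ell^2(X)$. For $w\in E^X_f$, the equation $Pw=w$ gives
\[
(1-P)\big((1-\one_f)w\big)
=\sum_{x,y}P(x,y)\big(\one_f(y)-\one_f(x)\big)w(y)\,\delta_x.
\]
In each nonzero term, $\abs{w(y)}\le\norm w_f\,e^{\beta d(x,y)}$. By
Lemma \ref{lem:cross}, the right side is a norm convergent sum of rank
one operators from $E^X_f$ to $\ell^2(X)$. Applying $G_X$ proves the
claim.

Now let $u\in E^X(\rho)$ and $e=e_s$. We split
\[
(L_X^nu)_e=\sum_{e\to^nf}\one_fu_f+\sum_{e\to^nf}(1-\one_f)u_f.
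\]
The second sum depends compactly on $u$ in the $\ell^2$ norm, and
$\norm\cdot_e\le2\norm\cdot_{\ell^2}$.

For the first sum, write $f=\ga e_t$. The difference between
$d(z_0,\ga z_0)$ and $d(c_e,c_f)$ is uniformly bounded, so
\[
\norm{u_f}_f\le\norm{\rho(\ga)}\norm u\le Ce^{\kappa d(c_e,c_f)}\norm u.
\]
The discs $D_f$ with $e\to^nf$ are disjoint subsets of $D_e$. By
\eqref{eq:additive},
\[
\Big\lVert\sum_{e\to^nf}\one_fu_f\Big\rVert_e
\le\max_{e\to^nf}e^{-\beta d(c_e,c_f)}\norm{u_f}_f
\le Ce^{-(\beta-\kappa)\delta n}\norm u.
\]
This is at most $\frac12\norm u$ for large $n$, which proves the first
assertion.

Suppose next that $L_Xu=u$. The sum of the $u_e$ over all edges leaving
a given vertex equals $u_e+u_{-e}$, for any one of those edges. So this
sum is the same at adjacent vertices, and it defines a single function
$U:X\to V$. This function satisfies $U(\ga x)=\rho(\ga)U(x)$, and such
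functions form a space of dimension $\abs{X/F}\dim V$. If $U=0$, then
$u_e=-u_{-e}$ is square summable on both sides of $c_e$. Since
$Pu_e=u_e$ and $\norm P<1$, it vanishes. Thus $u\mapsto U$ is
injective.
\end{proof}

\subsection{The Brownian operator}
Put $\Om_e=\Om\cap D_e$. For $\varphi\in E^0_e$, the function
$h^\Om_\varphi$ is square integrable on $\Om_{-e}$ by \eqref{eq:hOm}.
Let $E^\Om_e$ be the closure of these functions in $L^2(\Om_{-e})$. Its
elements are harmonic. If $e\to f$, then $\Om_{-e}\subset\Om_{-f}$, and
restriction maps $E^\Om_f$ to $E^\Om_e$. For $f>-e$ the flux
$\la^\Om_f$ is a bounded functional on $E^\Om_e$. Let $L_\Om$ be the
transfer operator on $E^\Om(\rho)$.

\begin{proposition}\label{prop:brownian}
Suppose that $\La$ is not contained in a circle.
\begin{enumerate}
\item The operator $L_\Om$ is compact.
\item If $w\in E^\Om_e$ and $\la^\Om_f(w)=0$ for all $f>-e$, then $w=0$.
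\item We have $\dim\mathcal H(\rho)\le\dim\ker(1-L_\Om)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $e\to f$. Choose a smooth function $\theta$ on $\Om$ that
equals $1$ on $\Om_{-f}\setminus A_f$ and vanishes near the closure of
$\Om_f$. For $w\in E^\Om_f$, the function
$\Delta(\theta w)=w\Delta\theta+2\nabla\theta\cdot\nabla w$ is
supported in a fixed compact subset of $\Om_{-f}$. By interior
estimates for harmonic functions, it depends compactly on $w$ in
$L^2$. On $\Om_{-e}$ we have $w=-G_\Om\Delta(\theta w)$, by
\eqref{eq:green}. So the restriction map is compact.

(2) This is Lemma \ref{lem:uc} of Appendix \ref{app:uc}, applied to
$-e$.

(3) For a harmonic function $u$ on $\Om$ put
\[
u_e=\chi_eu+G_\Om\Delta(\chi_eu).
\]
This is the unique harmonic function on $\Om$ with
$u_e-\one_eu\in L^2(\Om)$. Uniqueness gives
\begin{equation}\label{eq:decomp}
u_e=\sum_{e\to f}u_f,\qquad u_e+u_{-e}=u.
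\end{equation}

We claim that the restriction of $u_e$ to $\Om_{-e}$ belongs to
$E^\Om_e$. Let $q\in L^2(\Om_{-e})$, extended by zero, satisfy
$\int q\,h^\Om_f\,dA=0$ for all $f>e$. We must show that
$\int q\,u_e\,dA=0$. The function $v=G_\Om q$ is square integrable, and
it is harmonic on $\Om_e$. For $f>e$ the function $\chi_f$ vanishes on
$\Om_{-e}$, so \eqref{eq:hOm} gives
\[
\la^\Om_f(v)=\int q\,G_\Om\Delta\chi_f\,dA=\int q\,h^\Om_f\,dA=0.
\]
By Lemma \ref{lem:uc}, $v=0$ on $\Om_e$. Put
$\theta=1-\sum_{e\to f}\chi_f$. Then $\theta=1$ on $\Om_{-e}$, the
function $\theta u_e$ is square integrable, and $\Delta(\theta u_e)$
has compact support in $\Om_e$. By \eqref{eq:green},
\[
\int q\,u_e\,dA=\int q\,\theta u_e\,dA=-\int v\,\Delta(\theta u_e)\,dA=0.
\]
This proves the claim.

Now apply the construction to the coordinates of
$u\in\mathcal H(\rho)$. The family $(u_e|_{\Om_{-e}})$ lies in
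$E^\Om(\rho)$, and it is fixed by $L_\Om$ because of
\eqref{eq:decomp}. If this family is zero, then every $u_e$ vanishes on
the connected surface $\Om$ by analyticity. Hence $u=0$.
\end{proof}

\section{Comparison Theorem.}\label{sec:comparison}

We can now compare the two transfer operators.

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
For $\varphi\in E^0(\rho)$, define
\[
h^X\varphi=(h^X_{\varphi_e})\in E^X(\rho),\qquad
h^\Om\varphi=(h^\Om_{\varphi_e}|_{\Om_{-e}})\in E^\Om(\rho).
\]
Both maps commute with the transfer operators. Let $J$ be the closure
of the set of pairs $(h^X\varphi,h^\Om\varphi)$ in
$E^X(\rho)\oplus E^\Om(\rho)$, with the sum of the two norms. It is
invariant under $L_X\oplus L_\Om$, and we call the restriction $L_J$.
By Propositions \ref{prop:discrete} and \ref{prop:brownian}(1), both
$L_J$ and $L_\Om$ satisfy the hypothesis of Lemma \ref{lem:index}. So
$1-L_J$ and $1-L_\Om$ are Fredholm of index zero.

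The projection $J\to E^\Om(\rho)$ has dense range, by the definition of
$E^\Om_e$. It therefore induces a surjection from the cokernel of
$1-L_J$ onto the finite dimensional cokernel of $1-L_\Om$. Since both
indices vanish,
\begin{equation}\label{eq:first}
\dim\ker(1-L_\Om)\le\dim\ker(1-L_J).
\end{equation}

The projection $J\to E^X(\rho)$ is injective. To see this, let $f>-e$.
Functions in $E^0_e$ vanish on $\La_f$, so Proposition \ref{prop:flux}
and the continuity of the fluxes give
\[
\la^\Om_f(w_e)=c\,\la^X_f(u_e)\qquad\text{for all }(u,w)\in J.
\]
If $u=0$, then $w=0$ by Proposition \ref{prop:brownian}(2). Hence
\begin{equation}\label{eq:second}
\dim\ker(1-L_J)\le\dim\ker(1-L_X).
\end{equation}
Combining Proposition \ref{prop:brownian}(3), \eqref{eq:first},
\eqref{eq:second} and Proposition \ref{prop:discrete} proves the
theorem.
\end{proof}

Let $\rho_k$ be the representation of $F<\op{PSL}_2(\C)$ on
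$\op{Sym}^{2k}\C^2$, which has dimension $2k+1$.

\begin{lemma}\label{lem:RR}
We have $\dim\mathcal H(\rho_k)\ge(g-1)k^2$.
\end{lemma}

\begin{proof}
View $z\in\hat\C$ as a line in $\C^2$. Let
$W_j(z)\subset\op{Sym}^{2k}\C^2$ consist of the elements divisible by
the $j$-th power of a generator of this line. The $W_j$ are equivariant
holomorphic subbundles of the trivial bundle. We have
$W_j/W_{j+1}\cong\mathcal O(2k-2j)$, which is equivariantly the power
$\mathcal K^{j-k}$ of the canonical bundle.

Thus $W_{k+1}$ descends to a holomorphic bundle on $M$ with successive
quotients $\mathcal K_M,\mathcal K_M^2,\dots,\mathcal K_M^k$. By the
Riemann--Roch theorem, its space of holomorphic sections has dimension
at least
\[
\sum_{i=1}^k(2i-1)(g-1)=(g-1)k^2.
\]
Each section is an equivariant holomorphic function
$\Om\to\op{Sym}^{2k}\C^2$, and so belongs to $\mathcal H(\rho_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
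Put $k=k(\Ga)$. Replacing $\mu$ by $\frac12(\mu+\delta_1)$ changes
neither $\nu$ nor the moment condition, so we assume $\mu(1)>0$.

Choose $R$ so large that $2k/\tanh(R/2)<\alpha$. The group $\Ga$ is
residually finite. It has only finitely many conjugacy classes of
elements that move some point by at most $2R$. So there is a normal
subgroup $\Ga'$ of finite index that contains no such element other
than $1$. Then $M=\Ga'\backslash\D$ is a closed surface of some genus
$g\ge2$, with injectivity radius at least $R$.

By Lemma \ref{lem:schottky} we may write $M=F\backslash\Om$, where $F$
is a Schottky group whose limit set lies on no circle. Here
$\Om=N\backslash\D$ and $F=\Ga'/N$ for a normal subgroup $N$ of $\Ga'$.
The covering $p:\D\to\Om$ is a local isometry, and it is injective on
discs of radius $R$. By Lemma \ref{lem:koebe}, $\rho_k$ has growth less
than $\alpha$.

Move $o$ so that its stabilizer in $\Ga$ is trivial and $X=p(\Ga o)$
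misses the curves $c_e$. We identify $X$ with $N\backslash\Ga$, so that
$\abs{X/F}=[\Ga:\Ga']$. The process $p(Z_no)$ is the Markov chain on
$X$ with operator $P=\sum_\ga\mu(\ga)T_\ga$, where $T_\ga$ is right
translation by $\ga$. Conditions (1) and (2) of Definition
\ref{def:chain} are clear. The chain has an exponential moment of order
$\alpha$, because $p$ does not increase distances.

To check (3), suppose that unit vectors $u_n\in\ell^2(X)$ satisfy
$\norm{Pu_n}\to1$. Since $\mu(1)>0$, uniform convexity gives
$\norm{T_\ga u_n-u_n}\to0$ for $\ga$ in the support of $\mu$, and hence
for all $\ga\in\Ga$. So the Schreier graph of $N\backslash\Ga$, for a
finite generating set of $\Ga$, is amenable. This is impossible, since
the free group $F$ acts on that graph freely with finitely many orbits.

By the Gauss--Bonnet formula,
$4\pi(g-1)=[\Ga:\Ga']\op{Area}(\Ga\backslash\D)$. Lemma \ref{lem:RR}
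and \eqref{eq:k} now give
\[
\dim\mathcal H(\rho_k)\ge(g-1)k^2>\abs{X/F}\,(2k+1).
\]
By Theorem \ref{thm:comparison}, the measures $\nu_{p(o)}$ and
$\omega_{p(o)}$ are mutually singular. By Lemma \ref{lem:rays}, they
are the images of $\nu$ and of the visual measure at $o$ under one
Borel map. So $\nu$ is singular with respect to Lebesgue measure.
\end{proof}

\begin{remark}
Passing to $\Ga'$ multiplies $g-1$ and $\abs{X/F}$ by the same factor.
This is why the exponent depends only on the area, and why torsion
causes no difficulty. It matters here that we keep the whole chain on
$N\backslash\Ga$. The first return walk on $\Ga'$ has an exponential
moment, but possibly only one of small order.
\end{remark}

\appendix

\section{Unique continuation}\label{app:uc}

We use the notation of Sections \ref{sec:prelim}--\ref{sec:transfer}.

\begin{lemma}\label{lem:uc}
Suppose that $\La$ is not contained in a circle. Let $u$ be harmonic
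and square integrable on $\Om_e$, and suppose that $\la^\Om_f(u)=0$ for
all $f>e$. Then $u=0$.
\end{lemma}

\begin{proof}
We may assume that $u$ is real and that $D_e$ is a bounded domain in
$\C$. The mean value inequality, on hyperbolic discs of a fixed radius,
shows that $u(z)\to0$ as $z\to\La_e$. So $u$ extends by zero to a
continuous function on $D_e$. We first show that this extension is
harmonic.

Let $\psi\in C_c^\infty(D_e)$, and put
$\theta_n=1-\sum_{e\to^nf}\chi_f$. Then $\theta_n\psi$ has compact
support in $\Om_e$, so $\int u\,\Delta(\theta_n\psi)\,dA=0$. That is,
\begin{equation}\label{eq:weyl}
\int u\,\theta_n\Delta\psi\,dA
=\sum_{e\to^nf}\int_{A_f}u\,\big(\psi\,\Delta\chi_f
+2\nabla\chi_f\cdot\nabla\psi\big)\,dA.
\end{equation}
Since $\la^\Om_f(u)=0$, we may subtract from $\psi$ its mean over $A_f$
in the term indexed by $f$. There are only finitely many collars and
cutoff functions up to isometry. The Poincar\'e inequality therefore
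bounds that term by
$C\norm u_{L^2(A_f)}\norm{\nabla\psi}_{L^2(A_f)}$, with $C$ independent
of $f$. So the right side of \eqref{eq:weyl} is at most
\[
C\,\norm{\nabla\psi}_{L^2(\Om_e)}
\Big(\sum_{e\to^nf}\int_{A_f}u^2\,dA\Big)^{1/2}
\]
in absolute value. The Dirichlet integral of $\psi$ is conformally
invariant, hence finite. The last factor tends to zero, because
$u\in L^2$ and the collars are disjoint.

The measure $\Delta\psi\,dA$ is also conformally invariant. By bounded
convergence, the left side of \eqref{eq:weyl} tends to
$\int_{D_e}u\,(\psi_{xx}+\psi_{yy})\,dx\,dy$. This integral is
therefore zero, and $u$ is harmonic on $D_e$ by Weyl's lemma.

Suppose that $u\ne0$. Then its critical points are isolated. The set
$\La$ is perfect, and repelling fixed points are dense in it. So some
$\ga\in F$ has its repelling fixed point in $\La_e$ at a regular point
of $u$. Near that point, $\La$ lies in the zero set of $u$, which is a
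smooth arc.

Take a coordinate in which this point is $0$ and $\ga z=az$, with
$\abs a>1$. Let $\xi,\xi'\in\La\setminus\{0,\infty\}$. The points
$a^{-n}\xi$ and $a^{-n}\xi'$ tend to $0$ along the arc, so their
arguments have the same limit modulo $\pi$. Hence $\xi/\xi'$ is real.
Thus $\La$ lies in a circle, contrary to the hypothesis.
\end{proof}

\section{Choice of the Schottky group}\label{app:schottky}

A \emph{cut system} on a closed Riemann surface $M$ of genus $g$ is a
family of $g$ disjoint smooth simple closed curves with connected
complement. Koebe's retrosection theorem (see \cite{Bers}) states that
for every cut system there is a Schottky group $F$ with
$M=F\backslash\Om$, such that the $c_e$ are the lifts of the given
curves.

\begin{lemma}\label{lem:schottky}
If $g\ge2$, the cut system can be chosen so that $\La$ is not contained
in a circle.
\end{lemma}

\begin{proof}
The cut curves span a subspace $A\subset H_1(M;\Q)$ of dimension $g$,
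and $H_1(M;\Q)/A=H_1(F;\Q)$. Suppose that $\La$ lies in a circle. Then
$F$ preserves this circle and commutes with the reflection in it. The
reflection descends to an anticonformal involution $\iota$ of $M$ that
acts trivially on $H_1(M;\Q)/A$. So $A$ contains the $(-1)$-eigenspace
of $\iota$. Since $\iota$ reverses the intersection form, both of its
eigenspaces are isotropic, and hence of dimension $g$. Thus $A$ equals
the $(-1)$-eigenspace.

The surface $M$ has only finitely many anticonformal involutions. On
the other hand, $A$ takes infinitely many values as the cut system
varies. To see this, apply the powers of a Dehn twist about a curve
that meets one cut curve once and misses the others.
\end{proof}

\begin{lemma}\label{lem:koebe}
Suppose that the universal covering $\D\to\Om$ is injective on discs of
radius $R$, and put $r=\tanh(R/2)$. Then
\[
\norm{\rho_k(\ga)}\le Ce^{(2k/r)\,d(z_0,\ga z_0)}\qquad(\ga\in F).
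\]
\end{lemma}

\begin{proof}
Conjugate $F$ so that $0,\infty\in\La$, and write the metric of
$\Om\subset\C$ as $\varrho(z)\abs{dz}$. Given $z\in\Om$, let $\phi$ be
a universal covering from the unit disc with $\phi(0)=z$. It is
univalent for $\abs w<r$, so Bieberbach's inequality gives
$\abs{\phi''(0)/\phi'(0)}\le4/r$. Differentiating
\[
\log\varrho(\phi(w))=\log\frac2{1-\abs w^2}-\log\abs{\phi'(w)}
\]
at $w=0$, we find that the hyperbolic gradient of $\log\varrho$ has
norm at most $2/r$.

Let $(a_{ij})\in\op{SL}_2(\C)$ represent $\ga\in F$. Since $\ga$ is an
isometry of $\Om$,
\[
\abs{a_{21}z+a_{22}}^2=\abs{\ga'(z)}^{-1}
=\frac{\varrho(\ga z)}{\varrho(z)}\le e^{(2/r)\,d(z,\ga z)}.
\]
Taking two fixed values of $z$ gives
$\abs{a_{21}}+\abs{a_{22}}\le Ce^{d(z_0,\ga z_0)/r}$. The same argument
in the coordinate $1/z$ bounds the first row. The entries of
$\rho_k(\ga)$ are homogeneous polynomials of degree $2k$ in the
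$a_{ij}$, and the lemma follows.
\end{proof}

\section{Geodesic rays}\label{app:rays}

We keep the notation of the proof of Theorem \ref{thm:main}. Let
$r_\eta$ be the geodesic ray from $o$ to $\eta\in\pa\D$. Let $y_n$ be
either $Z_no$ or Brownian motion in $\D$ at time $n$, started at $o$.
In both cases there is a constant $\ell>0$ such that, almost surely,
$y_n$ converges to a point $\eta\in\pa\D$ and
\begin{equation}\label{eq:track}
d\big(y_n,r_\eta(\ell n)\big)=o(n).
\end{equation}
See \cite{Kai00} for walks with finite first moment and \cite{Prat} for
Brownian motion. The law of $\eta$ is $\nu$ in the first case, and the
visual measure at $o$ in the second.

\begin{lemma}\label{lem:rays}
Put $\Pi(\eta)=\lim_{t\to\infty}p(r_\eta(t))$ whenever this limit
exists and lies in $\La$. Then $\Pi$ is defined almost everywhere for
$\nu$ and for the visual measure at $o$. It maps these measures to
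$\nu_{p(o)}$ and $\omega_{p(o)}$ respectively.
\end{lemma}

\begin{proof}
The ball of radius $\epsilon n$ about $p(o)$ has area
$O(e^{\epsilon n})$ and contains $O(e^{\epsilon n})$ points of $X$.
Both $P$ and $\exp\Delta$ have $L^2$ norm less than $1$. By the
Cauchy--Schwarz inequality, there is $\epsilon>0$ for which the
probability that $p(y_n)$ lies in this ball decays exponentially. So
almost surely $d(p(o),p(y_n))\ge\epsilon n$ for large $n$.

By \eqref{eq:track}, the path $p(r_\eta[\ell n,\ell n+\ell])$ stays
within $o(n)$ of $p(y_n)$. For each fixed edge $e$ and all large $n$,
it therefore lies on the same side of $c_e$ as $p(y_n)$. Hence
$\Pi(\eta)=\lim p(y_n)$ almost surely.
\end{proof}

The passage from singularity to a drop in dimension uses an invariant
measure for the geodesic flow, in the manner of Kaimanovich
\cite{Kai94}.

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Let $Y=\Ga\backslash\op{PSL}_2(\R)$, with its geodesic flow and
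normalized volume $\op{vol}$. Extend the walk to negative times, using
independent increments indexed by $\mathbb Z$. Its limits $\eta_-$ and
$\eta_+$ are independent, and they are almost surely distinct because
$\nu$ has no atoms. Let $\zeta$ be the geodesic from $\eta_-$ to
$\eta_+$. Let $t_n$ be the time at which $\zeta$ meets the horocycle
through $Z_no$ centered at $\eta_+$, normalized by $t_0=0$. Then $t_1$
is integrable, and $t_n/n\to\ell$ by \eqref{eq:track}.

For continuous $\psi$ on $Y$, the integral
$\int_0^{t_n}\psi(\zeta'(t))\,dt$ is a Birkhoff sum for the shift on
the increments. So the time averages of $\psi$ along $\zeta$, and hence
along $r_{\eta_+}$, converge almost surely to
\[
\mathsf m(\psi)=\frac1\ell\,\mathbb E\int_0^{t_1}\psi(\zeta'(t))\,dt.
\]
By Theorem \ref{thm:main}, $\nu$ is carried by a $\Ga$-invariant
Lebesgue null set. The probability measure $\mathsf m$ is carried by
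the vectors pointing to that set, so $\mathsf m\ne\op{vol}$. Choose a
Lipschitz function $\psi$ with
$\abs{\mathsf m(\psi)-\op{vol}(\psi)}=3\epsilon>0$. Let $B_T$ be the
set of $\eta$ for which the average of $\psi$ along $r_\eta[0,T]$
differs from $\op{vol}(\psi)$ by more than $2\epsilon$. Then
$\nu$-almost every $\eta$ lies in $B_T$ for all large integers $T$.

By the large deviation bound for volume preserving Anosov flows
\cite{Kif}, the vectors whose average over $[0,T]$ differs from
$\op{vol}(\psi)$ by at least $\epsilon$ have volume $O(e^{-aT})$, for
some $0<a<1$. Moving $\eta$ by at most $e^{-T}$ changes the average by
$O(1/T)$. So does replacing the initial vector by one at bounded
distance with the same endpoint. Hence the $e^{-T}$-neighborhood of
$B_T$ has Lebesgue measure $O(e^{-aT})$, and $B_T$ is covered by
$O(e^{(1-a)T})$ arcs of length $e^{-T}$. The set
$\bigcup_n\bigcap_{T\ge n}B_T$ therefore carries $\nu$ and has
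Hausdorff dimension at most $1-a$.
\end{proof}

\end{document}
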